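\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bk}{\mathbf k}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\HH}{\widetilde{\mathrm H}}
\DeclareMathOperator{\link}{link}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\rank}{rank}

\title{Exact Nonvanishing and Normal Distribution for Syzygies of Random Flag Complexes}
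\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erman and Yang showed that certain rows of the Betti table of a random flag complex consist almost entirely of nonzero entries, and they conjectured that these rows are normally distributed. Throughout their range of parameters, and over every field, we determine exactly which entries are nonzero and we prove the conjecture, with an explicit center. The main tool is a filling theorem for integral cycles. It also gives the sharp vanishing threshold for the integral homology of random flag complexes, and with it Kahle's bouquet of spheres conjecture.
\end{abstract}

\maketitle

\setcounter{section}{1}

We describe the support and the shape of each row of the Betti table of a random flag complex. Both are governed by one elementary statistic, the number of common neighbors of a clique.

Let $G\sim G(n,p)$ be an Erd\H{o}s--R\'enyi graph and let $\Delta\sim\Delta(n,p)$ be the simplicial complex of its cliques. For a field $\bk$, let $I_\Delta\subseteq S=\bk[x_1,\dots,x_n]$ be the Stanley--Reisner ideal. Row $k$ of the Betti table is the sequence $i\mapsto\beta_{i,i+k}(S/I_\Delta)$. A $k$-clique is a clique with $k$ vertices. We write $\deg(\sigma)$ for the number of common neighbors of a clique $\sigma$, and we set
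\[
\delta_k:=\min\{\deg(\sigma):\sigma\text{ is a $k$-clique of }G\}.
\]

Erman and Yang \cite{EY} proposed these ideals as a model for two phenomena in asymptotic syzygies. Ein and Lazarsfeld \cite{EL} proved that, for very positive embeddings of a variety, almost every entry in the relevant rows is nonzero. Ein, Erman, and Lazarsfeld \cite{EEL} conjectured that each such row approaches a Gaussian. The analogue of the first statement is \cite[Theorem~1.3]{EY}: the proportion of nonzero entries in row $k$ tends to $1$ if $n^{-1/r}\ll p\ll1$ and $1\le k\le r+1$. All of these cases satisfy the following hypothesis:
\begin{equation}\label{eq:H}
k\geq 1\text{ is fixed},\qquad p\to0,\qquad np^{k-1}\to\infty .
\end{equation}
Our first result replaces the limiting proportion by an exact answer.

\begin{theorem}\label{thm:nonvanishing}
Assume \eqref{eq:H}. With high probability, for every field $\bk$ and every $i$,
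\[
\beta_{i,i+k}(S/I_\Delta)\neq0\quad\Longleftrightarrow\quad k\le i\le n-k-\delta_k .
\]
\end{theorem}

For $k=1$, the right endpoint expresses the theorem of Bollob\'as and Thomason \cite{BT} that the connectivity of a random graph equals its minimum degree. Babson and Welker \cite[\S1]{BW} obtained the right endpoint for $k=2$ and $\bk=\FF_2$, when $n^{-\alpha}\le p\ll1$ with $\alpha<\frac1{10}$. They conjectured that it holds over $\FF_2$ for each $k$ once $\alpha$ is small enough, and Theorem~\ref{thm:nonvanishing} contains that conjecture. The independence of the field is notable, because the Betti numbers themselves can depend on the characteristic with high probability \cite{BEY}.

We next turn to the shape of the rows. Erman and Yang proved that the first row is Gaussian when $p=c/n$ with $0<c<1$ \cite[Theorem~1.4 and Corollary~1.5]{EY}. They conjectured that every row covered by their nonvanishing theorem is normally distributed \cite[Conjecture~6.4]{EY}. Dochtermann and Newman \cite[Theorem~6]{DN} later decided, for $\bk=\QQ$, $p=n^{-\alpha}$ and $i=n^\gamma$ with $\gamma<1$, whether $\beta_{i,i+k}/\binom n{i+k}$ tends to $0$ or to $\infty$ away from the boundary exponents. That result does not reach the middle of the row. We prove the conjecture in its whole range.

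\begin{theorem}\label{thm:normal}
Assume \eqref{eq:H}. Let $b_k:=\sum_i\beta_{i,i+k}(S/I_\Delta)$ and $\mu:=(n-\delta_k)/2$. Then
\[
\sup_{\bk}\ \sup_i\ \left|\sqrt{\frac{\pi n}{2}}\cdot\frac{\beta_{i,i+k}(S/I_\Delta)}{b_k}-e^{-2(i-\mu)^2/n}\right|\longrightarrow0
\]
in probability.
\end{theorem}

Thus the rescaled entry at $i=\mu+a\sqrt n/2$ converges to $e^{-a^2/2}$. One may replace $\mu$ by $n/2$, as in \cite[Corollary~1.5]{EY}, precisely when $p\ll n^{-1/(2k)}$. For larger $p$ the peak moves to the left; see Remark~\ref{rmk:center}. Once $np^k$ is at least logarithmic, we can say much more.

\begin{theorem}\label{thm:formula}
Fix $k\ge1$ and $c,\epsilon>0$, and suppose that $p\to0$ and $np^k\ge c\log n$. With high probability,
\[
\beta_{i,i+k}(S/I_\Delta)=(1+o(1))\sum_{\sigma\text{ a $k$-clique}}\binom{n-k-\deg(\sigma)}{i},
\]
uniformly over all fields and all $\epsilon n\le i\le(1-\epsilon)n$.
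\end{theorem}

Here is the source of this formula. By Hochster's formula, $\beta_{i,i+k}$ adds up the dimensions of $\HH_{k-1}(\Delta|_W;\bk)$ over the sets $W$ of $i+k$ vertices. A $k$-clique $\sigma\subseteq W$ with no common neighbor in $W$ gives a cocycle, and the binomial coefficient counts the sets $W$ for which this happens. The difficulty is to rule out all other homology. Since the sum may be carried by an exponentially small fraction of the sets $W$, this must be done with a very small probability of error.

Even for the single set $W=[n]$, this was an open problem in positive characteristic, to our knowledge. Kahle \cite{Kah14} found the sharp vanishing threshold for $\HH_{k-1}(\Delta;\QQ)$ by Garland's spectral method, which requires characteristic zero. DeMarco, Hamm, and Kahn \cite{DHK} did the same for $\HH_1(\Delta;\FF_2)$. Over $\ZZ$, vanishing was known for $p$ above roughly $n^{-1/(2k-1)}$ \cite[Theorem~3.4]{Kah09}, while the rational threshold is near $n^{-1/k}$. We close this gap.

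\begin{theorem}\label{thm:integral}
Assume \eqref{eq:H} and write $np^k=\frac{k+1}2\log n+\frac{k-1}2\log\log n+t_n$. The following hold with high probability.
\begin{enumerate}
\item If $t_n\ge-\frac14\log n$, then $\HH_{k-1}(\Delta;\ZZ)$ is free, and its rank is the number of $k$-cliques of degree $0$.
\item If $t_n\to\infty$, then $\HH_j(\Delta;\ZZ)=0$ for all $j\le k-1$.
\item If $t_n\to-\infty$, then $\HH_{k-1}(\Delta;\ZZ)$ has positive rank.
\end{enumerate}
\end{theorem}

Part (3) is essentially in \cite{Kah14} and is included for comparison. As consequences, Corollary~\ref{cor:bouquet} proves Kahle's bouquet of spheres conjecture, and Corollary~\ref{cor:pdim} extends the rational computation of projective dimension in \cite{DN} to all fields.

These results rest on a filling theorem (Theorem~\ref{thm:filling}), which says that a cycle bounds if each of its faces has many common neighbors. We prove it by adding vertices one at a time and showing that each one destroys a definite fraction of the surviving homology. The strategy of shrinking homology by successive random additions, combined with a determinant bound on torsion, is due to Hoffman, Kahle, and Paquette \cite{HKP} in the Linial--Meshulam model. The sharp integral threshold in that model was found in \cite{LP,NP}. There the top faces are independent, which is far from true in a flag complex. Our substitute is a system of generators adapted to each new vertex, built from chain-level cones of the kind used for coboundary expansion \cite{Gro}.

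Section~\ref{sec:background} fixes notation and collects estimates on clique degrees. Section~\ref{sec:filling} proves the filling theorem, and Section~\ref{sec:threshold} derives Theorem~\ref{thm:integral} from it. We prove Theorem~\ref{thm:nonvanishing} in Section~\ref{sec:nonvanishing}, and Theorems~\ref{thm:formula} and~\ref{thm:normal} in Section~\ref{sec:normal}. The two corollaries appear in Section~\ref{sec:pdim}.

\section{Background and Notation}\label{sec:background}

For a set of vertices $\sigma$, let $N(\sigma)$ be the set of vertices adjacent to every vertex of $\sigma$, and let $\deg_B(\sigma)=|N(\sigma)\cap B|$. A $k$-clique $\sigma\subseteq W$ is \emph{isolated in $W$} if $\deg_W(\sigma)=0$. Two $k$-cliques are \emph{adjacent} if their union is a $(k+1)$-clique. We write $F_j$ for the number of $j$-cliques of $G$, with $F_0=1$.

Chain complexes are augmented, and coefficients are integral unless a field is shown. We write $v*z$ for the cone on a chain $z$, so that $\partial(v*z)=z-v*\partial z$. With $h(W):=\dim_\bk\HH_{k-1}(\Delta|_W;\bk)$, Hochster's formula \cite[Theorem~5.5.1]{BH} reads
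\begin{equation}\label{eq:hochster}
\beta_{i,i+k}(S/I_\Delta)=\sum_{|W|=i+k}h(W).
\end{equation}

We use the Chernoff bounds \cite[\S2.1]{JLR}. A binomial or hypergeometric variable $\xi$ of mean $m$ satisfies $\bP[\xi\le m/2]\le e^{-m/8}$ and $\bP[\xi\ge2m]\le e^{-m/3}$. A binomial variable also satisfies $\bP[\xi\ge t]\le(em/t)^t$.

Given a scale $\lambda\to\infty$, an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $e^{-\omega(\lambda)}$. That is, for each fixed $K$ the failure probability is eventually below $e^{-K\lambda}$. A binomial variable of mean $\gg\lambda$ is w.o.p.\ within a factor $2$ of its mean. One of mean $o(\lambda)$ is w.o.p.\ at most $\epsilon\lambda$, for any fixed $\epsilon>0$, and one of mean $O(\lambda)$ is w.o.p.\ at most $\lambda^2$.

\begin{remark}\label{rmk:wop}
All data depend on $n$, and our statements apply to arbitrary sequences of data. They therefore hold uniformly over any family of data obeying common bounds. This allows us to apply them after conditioning, and to take union bounds over $e^{O(\lambda)}$ events.

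Suppose also that $W$ is a random set independent of $G$ and that some property of $(G,W)$ holds w.o.p. By Markov's inequality, w.o.p.\ $G$ is a graph for which the property fails with probability $e^{-\omega(\lambda)}$ over the choice of $W$.
\end{remark}

Outside Section~\ref{sec:filling}, we always set
\begin{equation}\label{eq:f}
\lambda:=np^k,\qquad f:=\bE[F_k]=\binom nkp^{\binom k2}\sim\frac{n^{(k+1)/2}\lambda^{(k-1)/2}}{k!}.
\end{equation}
We call $p$ \emph{sparse} if $\lambda\le\frac1{10k}\log n$, and \emph{dense} if $\lambda\ge c\log n$ for some constant $c>0$. By passing to subsequences, we may always assume that one of the two holds. We split into other cases in the same way without comment.

Let $\sigma\ne\sigma'$ be $k$-sets and let $s,t\in[0,1]$, with the convention $0^0=1$. Conditionally on the edges inside $\sigma\cup\sigma'$, we have
\begin{equation}\label{eq:pair}
\bE\big[s^{\deg(\sigma)}t^{\deg(\sigma')}\big]\le\exp\big(-(2-s-t)\lambda+O(p\lambda+p)\big).
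\end{equation}
Indeed, the vertices outside $\sigma\cup\sigma'$ contribute independent factors, each with mean at most $1-(2-s-t)p^k+p^{k+1}$. The expected number of ordered pairs of adjacent $k$-cliques is at most $kf\lambda$.

\begin{lemma}\label{lem:moment}
Assume \eqref{eq:H}.
\begin{enumerate}
\item We have $F_k/f\to1$ in probability. If $\lambda\to\infty$, then $\delta_k\le2\lambda$ with high probability.
\item Fix $s\in[0,1]$. If $\lambda=O(\log n)$ and $fe^{-(1-s)^2\lambda}\to\infty$, then the sum $\sum_\sigma s^{\deg(\sigma)}$ over all $k$-cliques is $(1+o(1))fe^{-(1-s)\lambda}$ with high probability.
\end{enumerate}
\end{lemma}

\begin{proof}
In (2) we have $p\lambda\to0$, so the mean of the sum is asymptotic to $fe^{-(1-s)\lambda}$. The expected number of ordered pairs of $k$-cliques sharing exactly $j$ vertices is at most $f^2$ for $j=0$. For $1\le j<k$ it is $O(f^2n^{-j}p^{-\binom j2})=o(f^2)$. By \eqref{eq:pair}, distinct pairs thus contribute at most $(1+o(1))f^2e^{-2(1-s)\lambda}$ to the second moment. The diagonal contributes $(1+o(1))fe^{-(1-s^2)\lambda}$, which is of smaller order by hypothesis. Chebyshev's inequality gives (2).

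For $s=1$ this argument needs no bound on $\lambda$, and $f\to\infty$, so $F_k/f\to1$. If $\lambda\to\infty$, then the expected number of $k$-cliques of degree above $2\lambda$ is $o(f)$, which completes (1).
\end{proof}

\begin{lemma}\label{lem:sparse}
Assume \eqref{eq:H} and that $p$ is sparse. With high probability $\delta_k=0$ and, for every field and every $n/3\le m\le n$, the average of $h(W)$ over all $m$-sets $W$ is at least $4^{-k}fe^{-\lambda}$.
\end{lemma}

\begin{proof}
We have $e^\lambda/(np^{k-1})\to0$. This follows from \eqref{eq:H} if $\lambda\le1$, and from $np^{k-1}\ge n^{1/k}$ otherwise. Hence $\bE[F_{k-1}]=o(fe^{-\lambda})$ and $fe^{-\lambda}\to\infty$. By Lemma~\ref{lem:moment}(2) with $s=0$, there are $(1+o(1))fe^{-\lambda}$ $k$-cliques of degree $0$. Each lies in a fraction at least $3^{-k}-o(1)$ of the $m$-sets. Those lying in $W$ give linearly independent cocycles on $\Delta|_W$, while the coboundaries have dimension at most $F_{k-1}$.
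\end{proof}

\section{Filling Theorem}\label{sec:filling}

To make an induction on $k$ possible, we allow a small set of faces to be forbidden in advance. In this section $p\to0$ and $\lambda\to\infty$, and $G$ is a random graph with edge probability $p$ on a set $V$ with $\log|V|=O(\lambda)$. Its flag complex is $\Delta$.

\begin{defn}
A \emph{base} is a set $B\subseteq V$ with $|B|p^k=\Theta(\lambda)$. Given a constant $\theta>0$, a $k$-set $\sigma$ is \emph{$B$-thick} if $\deg_B(\sigma)\ge\theta\lambda$. A $(k-1)$-chain is $B$-thick if every face in its support is.

For $C\subseteq V$, a \emph{$j$-host over $C$} is a simplicial complex $Y$ with vertices in $V$ and with the following property. For every face $\tau\in Y$ with $|\tau|\le j$, including $\tau=\emptyset$, all but $o(|C|)$ vertices $v\in C$ satisfy $\tau\cup v\in Y$. The bound $o(|C|)$ is uniform in $\tau$.
\end{defn}

Hosts are not random. When we build one from some of the edges, we first condition on those edges, and then use it on a vertex set whose internal edges have not been revealed. Given a host $Y$, we write $X:=\Delta\cap Y$. Degrees are always measured in $G$.

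\begin{theorem}[Filling Theorem]\label{thm:filling}
Fix $k\ge1$ and $\theta>0$. Let $B$ be a base and let $Y$ be a $k$-host over $B$. Then w.o.p., for every $W$ with $B\subseteq W\subseteq V$, every $B$-thick $(k-1)$-cycle of $X|_W$ is a boundary in $X|_W$.
\end{theorem}

The theorem becomes stronger as $\theta$ decreases. In its proof and in the lemmas below, we therefore assume that $|B'|p^k\ge20\theta\lambda$ for each of the finitely many bases $B'$ that we choose. We first record a consequence which is also needed in the induction.

\begin{cor}\label{cor:acyclic}
Fix $j\ge0$. If $|C|p^j\gg\lambda$ and $Y$ is a $j$-host over $C$, then w.o.p.\ $\HH_{j-1}(X|_W)=0$ for all $W\supseteq C$.
\end{cor}

\begin{proof}
For $j=0$, the host has a vertex in $C$. For $j\ge1$, w.o.p.\ every $j$-set has at least $|C|p^j/4$ common neighbors in $C$. Apply the case $k=j$ of Theorem~\ref{thm:filling} at the larger scale $|C|p^j$.
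\end{proof}

An intersection of two $j$-hosts over $C$ is again one. A $j$-host over $C$ is also a $j$-host over any subset of size $\Theta(|C|)$. If $|C|\to\infty$, the link of a vertex in a $j$-host over $C$ is a $(j-1)$-host over $C$. We need two further constructions. For disjoint sets $U,D\subseteq V$ and $j\geq1$, let
\[
T_j(U,D):=\{\tau\subseteq U:\ \deg_D(\pi)\ge\theta\lambda\text{ for every $j$-subset }\pi\subseteq\tau\}.
\]
This complex depends only on the edges between $U$ and $D$, and it contains every subset of $U$ with fewer than $j$ elements.

\begin{lemma}\label{lem:hosts}
\
\begin{enumerate}
\item If $Y$ is a $j$-host over $C$, $|C|p\gg\lambda$, and $u\notin C$, then w.o.p.\ $Y$ is a $j$-host over $C\cap N(u)$.
\item If $|D|p^j\ge4\theta\lambda$, $C\subseteq U$, and $|C|\to\infty$, then w.o.p.\ $T_j(U,D)$ is a $k$-host over $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
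For (1), suppose each relevant face has at most $\eta|C|$ exceptional vertices, where $\eta\to0$ so slowly that $\eta|C|p\gg\lambda$. W.o.p.\ each face has at most $2\eta|C|p$ of them in $N(u)$, and $|C\cap N(u)|\ge|C|p/2$.

For (2), fix a $(j-1)$-set $\pi\subseteq U$ and reveal its edges to $D$. W.o.p.\ $\deg_D(\pi)\ge|D|p^{j-1}/2$. The events $\deg_D(\pi\cup v)<\theta\lambda$, for $v\in C\setminus\pi$, are then independent, and each has probability at most $e^{-\theta\lambda/4}$. Put $\eta=\min(|C|,\lambda)^{-1/2}$. The probability that more than $\eta|C|$ of them occur is at most $2^{|C|}e^{-\eta|C|\theta\lambda/4}=e^{-\omega(\lambda)}$. Take a union bound over $\pi$. Then each face with at most $k$ vertices has at most $2^k\eta|C|$ exceptional vertices in $C$.
\end{proof}

The next two lemmas move a cycle within its homology class. The first changes the base in which thickness is measured. Given a base $B'$ and a $k$-set $\sigma$, call $v\in N(\sigma)$ \emph{spoiled} if some $k$-subset of $\sigma\cup v$ containing $v$ is not $B'$-thick.

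\begin{lemma}\label{lem:change}
Let $B,B'$ be bases and let $Y$ be a $k$-host over $B$. The following hold w.o.p.
\begin{enumerate}
\item Every $k$-set has at most $k\sqrt\lambda$ spoiled common neighbors in $B$.
\item For all $W\supseteq B$, every $B$-thick $(k-1)$-cycle of $X|_W$ is homologous in $X|_W$ to a $B'$-thick cycle. If $k=1$, the new cycle can be chosen in $X|_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\sigma$ and reveal the edges meeting it. W.o.p.\ $\deg_B(\sigma)\le\lambda^2$ and, for each $(k-1)$-subset $\tau\subset\sigma$, the set $D_\tau=(B'\cap N(\tau))\setminus(\sigma\cup N(\sigma))$ has at least $|B'|p^{k-1}/3$ elements. The vertices of $B\cap N(\sigma)$ have independent neighborhoods in $D_\tau$. Each has fewer than $\theta\lambda$ neighbors there with probability at most $e^{-\theta\lambda/4}$. The probability that this happens for at least $\sqrt\lambda$ of them is at most $(\lambda^2e^{-\theta\lambda/4})^{\sqrt\lambda}=e^{-\omega(\lambda)}$. This proves (1).

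For a $k$-set $\sigma\in Y$, the number of $v\in B\cap N(\sigma)$ with $\sigma\cup v\notin Y$ is binomial with mean $o(\lambda)$. W.o.p.\ it is at most $\theta\lambda/2$ for all $\sigma$. So every $B$-thick face $\sigma$ of $X$ lies in a face $\sigma\cup v\in X$ with $v\in B$ unspoiled. Use $\partial(v*\sigma)$ to replace each face $\sigma$ of the cycle by the other facets of $\sigma\cup v$.
\end{proof}

The second lemma moves a cycle into the base, while respecting an additional host.

\begin{lemma}\label{lem:push}
Let $k\ge2$ and assume Theorem~\ref{thm:filling} for $k-1$. Let $B$ be a base, $Y$ a $k$-host over $B$, and $Y'$ a $(k-1)$-host over $B$. Then w.o.p., for all $W\supseteq B$, every $B$-thick $(k-1)$-cycle of $X|_W\cap Y'$ is homologous in $X|_W$ to a $B$-thick cycle of $X|_B\cap Y'$.
\end{lemma}

\begin{proof}
Fix a vertex $u\notin B$ of $Y$. Reveal $N=N(u)$, and then the edges between $N$ and $B\setminus N$. Put $C=B\cap N$. Since $k\ge2$, w.o.p.\ $|C|=\Theta(|B|p)$, and so $|C|p^{k-1}=\Theta(\lambda)$. By Lemma~\ref{lem:hosts}, w.o.p.
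\[
Y_u:=\link_Y(u)\cap Y'\cap T_k(N,B\setminus N)
\]
is a $(k-1)$-host over $C$. No edge inside $N$ has been revealed. Thus w.o.p.\ the conclusion of Theorem~\ref{thm:filling} for $k-1$ holds for the vertex set $N$, the base $C$ and the host $Y_u$. Assume this for all $u$.

Let $z$ be a $B$-thick cycle of $X|_W\cap Y'$ involving a vertex $u\notin B$. Write $z=u*\zeta+z'$, where $\zeta$ and $z'$ do not involve $u$. Then $\zeta$ is a $(k-2)$-cycle of $\Delta|_{W\cap N}\cap Y_u$. Each of its faces $\rho$ satisfies $\deg_C(\rho)=\deg_B(\rho\cup u)\ge\theta\lambda$. Hence $\zeta=\partial\xi$ for a chain $\xi$ of $\Delta|_{W\cap N}\cap Y_u$. By the definition of $Y_u$, the chain $\xi$ is $B$-thick and lies in $Y'$, and $u*\xi$ lies in $X|_W$. Therefore
\[
z+\partial(u*\xi)=z'+\xi
\]
is a $B$-thick cycle of $X|_{W\setminus u}\cap Y'$. Replace $W$ by $W\setminus u$ and repeat.
\end{proof}

Finally, we need two standard facts about abelian groups.

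\begin{lemma}\label{lem:groups}
\
\begin{enumerate}
\item Let $\ell$ be either the rank, on finitely generated abelian groups, or the composition length, on finite abelian groups. Suppose $x_1,\dots,x_r$ generate $M$, and $J\subseteq[r]$ is a random set containing each index with probability at least $q$. Then $\bE\big[\ell(M/\langle x_i:i\in J\rangle)\big]\le(1-q)\ell(M)$.
\item For a simplicial complex on at most $m$ vertices, the torsion subgroup of $\HH_{k-1}$ has length at most $km^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_i=\langle x_1,\dots,x_i\rangle/\langle x_1,\dots,x_{i-1}\rangle$, so that $\sum_i\ell(M_i)=\ell(M)$. For $i\in J$, the corresponding quotient formed from the generators indexed by $J$ surjects onto $M_i$. Hence $\ell(\langle x_i:i\in J\rangle)\ge\sum_{i\in J}\ell(M_i)$, and (1) follows.

The group in (2) is the torsion subgroup of the cokernel of $\partial_k$. Its order divides every $r\times r$ minor of $\partial_k$, where $r=\rank\partial_k\le m^k$. Hadamard's inequality bounds these minors by $(k+1)^{r/2}$.
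\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
After adjusting $\theta$, we may assume that $\lambda=|B|p^k$.

Suppose first that $k=1$. By Lemma~\ref{lem:change}(2), it suffices to show that the $B$-thick vertices of $X|_B$ lie in a single component. W.o.p.\ each of them has at least $\theta\lambda/2$ neighbors in $X|_B$, as in the proof of that lemma. A component with $s\le|B|/2$ vertices contains a spanning tree, and at least $s|B|/3$ edges of $Y|_B$ leaving it are missing from $G$. The expected number of such components is thus at most
\[
\binom{|B|}{s}s^{s-2}p^{s-1}e^{-s\lambda/3}\le|B|\big(e\lambda e^{-\lambda/3}\big)^s .
\]
The sum over $s\ge\theta\lambda/2$ is $e^{-\Omega(\lambda^2)}$. So w.o.p.\ every $B$-thick vertex of $X|_B$ lies in a component with more than $|B|/2$ vertices, and there is only one such component.

Now let $k\ge2$. Assume the theorem, and hence Corollary~\ref{cor:acyclic}, for all smaller indices. Fix an integer $K\geq1$. Partition $B=Q\sqcup A$ into two nearly equal parts, and partition
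\[
A=A_0\sqcup A_1\sqcup\dots\sqcup A_K\sqcup P_1\sqcup P_2
\]
into nearly equal parts. All these sets are bases, and we take $\theta$ small in terms of $K$. Put $U=A_1\cup\dots\cup A_K$. Let $Z$ be the group of $A$-thick $(k-1)$-cycles of $X|_A$, and let $M$ be its image in $\HH_{k-1}(X|_A)$.

By Lemmas~\ref{lem:change}(2) and~\ref{lem:push}, w.o.p.\ every $B$-thick cycle of any $X|_W$ with $W\supseteq B$ is homologous in $X|_W$ to an element of $Z$. It therefore suffices to show that every element of $Z$ bounds in $X|_B$. Steps 1 and 2 attach $K$ generating sets of $M$ to each vertex $v\in Q$ of $Y$. Step 3 uses them to kill $M$.

\smallskip
\emph{Step 1: moving cycles.} Fix such a vertex $v$. Reveal $C_1=N(v)\cap P_1$ and $C_2=N(v)\cap P_2$. W.o.p.\ $|C_1|$ and $|C_2|$ are within a factor $2$ of their means, so both have order $\lambda/p^{k-1}$. Define
\[
R:=\link_Y(v)\cap T_{k-1}(U\cup C_1,C_2).
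\]
By Lemma~\ref{lem:hosts}, w.o.p.\ $R$ is a $(k-1)$-host over $C_1$ and over each of $A_1,\dots,A_K$.

We claim that w.o.p., for each $1\le j\le K$, every $z\in Z$ is homologous in $X|_A$ to an $A$-thick cycle of $\Delta|_{A_j}\cap R$. Lemmas~\ref{lem:change}(2) and~\ref{lem:push} move $z$ to an $A_0$-thick cycle of $X|_{A_0}$. Lemma~\ref{lem:change}(2), with $W=A_0$, then moves it to an $A_j$-thick cycle of $X|_{A_0}$. Now apply Lemma~\ref{lem:push} on the vertex set $A_0\cup A_j$, with base $A_j$ and with
\[
Y'=\{\tau\subseteq A_0\cup A_j:\ \tau\cap A_j\in R\}.
\]
This is a $(k-1)$-host over $A_j$ which contains every subset of $A_0$. It is determined by edges meeting $C_2\cup\{v\}$, so it is independent of the graph on $A_0\cup A_j$. The claim follows.

\smallskip
\emph{Step 2: generators.} For each face $\tau$ of $\Delta|_U\cap R$ with $|\tau|\le k-1$, we construct a chain $c(\tau)$ of dimension $|\tau|$ such that
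\[
\partial c(\tau)=\tau-c(\partial\tau),
\]
where $c$ is extended linearly. We proceed by induction on $|\tau|$. The right side is a cycle, by the same identity for smaller faces.

For $|\tau|\le k-2$ we choose $c(\tau)$ in $\Delta|_{C_1\cup\tau}\cap R$. This is possible w.o.p.\ by Corollary~\ref{cor:acyclic} on the vertex set $U\cup C_1$. Indeed, $|C_1|p^{k-2}\gg\lambda$, and $R$ is independent of the graph on that set.

For $|\tau|=k-1$, the cycle $\tau-c(\partial\tau)$ lies in $\Delta|_{C_1\cup\tau}\cap R$. So each of its faces has at least $\theta\lambda$ common neighbors in $C_2$. Apply the theorem for $k-1$ on the vertex set $U'=U\cup C_1\cup C_2$, with base $C_2$ and host $\link_Y(v)\cap T_k(U',A_0)$. By Lemma~\ref{lem:hosts} this is w.o.p.\ a $(k-1)$-host over $C_2$, and it is independent of the graph on $U'$. It also contains our cycle. We conclude that w.o.p., for all $\tau$ at once, we can choose $c(\tau)$ to be an $A_0$-thick chain of $\Delta|_{C_1\cup C_2\cup\tau}\cap\link_Y(v)$.

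For each $A$-thick $k$-clique $\sigma$ of $\Delta|_U\cap R$, set $z_{v,\sigma}:=\sigma-c(\partial\sigma)$. This is an element of $Z$, supported in $\Delta|_{C_1\cup C_2\cup\sigma}\cap\link_Y(v)$. These cycles have two properties.
\begin{enumerate}
\item[(a)] For each $1\le j\le K$, the classes of the $z_{v,\sigma}$ with $\sigma\subseteq A_j$ generate $M$. This follows from Step 1, since an $A$-thick cycle $z=\sum a_\sigma\sigma$ of $\Delta|_{A_j}\cap R$ satisfies $\sum a_\sigma z_{v,\sigma}=z-c(\partial z)=z$.
\item[(b)] If $\sigma\subseteq N(v)$, then $z_{v,\sigma}$ bounds the chain $v*z_{v,\sigma}$ of $X|_{A\cup v}$.
\end{enumerate}

\smallskip
\emph{Step 3: killing $M$.} Steps 1 and 2 depend only on the edges inside $A$ and the edges between $Q$ and $P_1\cup P_2$. W.o.p.\ they succeed for all $v$. Condition on such an outcome and fix the cycles $z_{v,\sigma}$. The edges between $Q$ and $U$ are still unrevealed.

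Choose disjoint sets $Q_1,Q_2\subseteq Q$ of vertices of $Y$, each of size at least $|B|/5$. Run through the pairs $(v,j)\in Q_1\times[K]$. At each pair, reveal the edges from $v$ to $A_j$, and divide the current quotient of $M$ by the classes $z_{v,\sigma}$ with $\sigma\subseteq A_j\cap N(v)$. Each $\sigma$ is selected with probability $p^k$. By (a) and Lemma~\ref{lem:groups}(1), each step multiplies the expected rank by at most $1-p^k$.

Let $M'$ be the image of $M$ in $\HH_{k-1}(X|_{A\cup Q_1})$. By (b), it is a quotient of the final group in this process. Hence
\[
\bE[\rank M']\le|B|^k(1-p^k)^{K|Q_1|}\le|B|^ke^{-K\lambda/5}.
\]
Condition also on the graph on $A\cup Q_1$, and suppose that $M'$ has rank $0$. Then $M'$ has length at most $k|B|^k$ by Lemma~\ref{lem:groups}(2). Repeat the process starting from $M'$, with $Q_2$ in place of $Q_1$ and length in place of rank. The image of $M$ in $\HH_{k-1}(X|_B)$ then has expected length at most $k|B|^ke^{-K\lambda/5}$.

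Altogether, the theorem fails with probability at most $(k+1)|B|^ke^{-K\lambda/5}+e^{-\omega(\lambda)}$. Since $\log|B|=O(\lambda)$ and $K$ is arbitrary, this completes the proof.
\end{proof}

\section{Integral Homology Thresholds}\label{sec:threshold}

We return to $V=[n]$ and $\lambda=np^k$. The filling theorem reduces the computation of homology to a count of cliques of small degree. For $W\subseteq[n]$, let $\cI(W)$ be the set of $k$-cliques isolated in $W$. Given $\theta>0$, let $\cJ(W)$ be the set of $k$-cliques $\sigma\subseteq W$ which satisfy $\deg_W(\sigma)\le k\sqrt\lambda$ and are adjacent to some $k$-clique $\sigma'\subseteq W$ with $\deg_W(\sigma')<\theta\lambda$.

\begin{prop}\label{prop:sandwich}
Suppose $p\to0$ is dense. Fix $\theta>0$ and a set $W$ with $|W|=\Theta(n)$. The following hold w.o.p.
\begin{enumerate}
\item The map $\HH_{k-1}(\Delta|_W)\to\ZZ^{\cI(W)}$ which records the coefficients of the isolated cliques is surjective.
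\item The group $\HH_{k-1}(\Delta|_W)$ is generated by at most $|\cI(W)|+|\cJ(W)|$ elements.
\item For every field, $|\cI(W)|\le h(W)\le|\cI(W)|+|\cJ(W)|$.
\end{enumerate}
\end{prop}

\begin{proof}
We may decrease $\theta$. The map in (1) is well defined because an isolated clique appears in no boundary. Split $W$ into halves $C$ and $D$. For each $k$-set $\sigma\subseteq W$, apply Corollary~\ref{cor:acyclic} with $j=k-1$ on the vertex set $C\cup\sigma$, using the host $T_k(C\cup\sigma,D\setminus\sigma)$ over $C$. We find that w.o.p., for every $k$-clique $\sigma\subseteq W$, the cycle $\partial\sigma$ bounds a chain $y$ whose faces all have common neighbors in $D$. If $\sigma\in\cI(W)$, then the cycle $\sigma-y$ maps to the basis vector of $\sigma$. This proves (1).

For (2), take $B=B'=W$ in Lemma~\ref{lem:change}. Let $E$ be the set of $k$-cliques in $W$ which have no unspoiled common neighbor in $W$. By part (1) of that lemma, w.o.p.\ $E\subseteq\cI(W)\cup\cJ(W)$. A cycle whose coefficients vanish on $E$ is homologous to a $W$-thick cycle, by replacing each face as in that lemma. It therefore bounds, by Theorem~\ref{thm:filling} with $Y$ the full simplex. So $\HH_{k-1}(\Delta|_W)$ is a quotient of a subgroup of $\ZZ^E$.

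Finally, w.o.p.\ $\HH_{k-2}(\Delta|_W)=0$ by Corollary~\ref{cor:acyclic}. The universal coefficient theorem now gives (3).
\end{proof}

\begin{lemma}\label{lem:adjacent}
Assume \eqref{eq:H} and $\lambda\ge\frac23\log f$. Then $p$ is dense, and with high probability there are no two adjacent $k$-cliques that both have degree less than $\lambda/50$.
\end{lemma}

\begin{proof}
Since $f\to\infty$, we have $\lambda\to\infty$, and density follows from \eqref{eq:f}. By \eqref{eq:pair} with $s=t=\frac1{10}$, the expected number of such pairs is at most $kf\lambda\cdot10^{\lambda/25}e^{-(1.8-o(1))\lambda}$. This tends to $0$ because $f\le e^{1.5\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
In (1), equation \eqref{eq:f} gives $\log f\le(\frac43+o(1))\lambda$. By Lemma~\ref{lem:adjacent}, with high probability $\cJ([n])$ is empty for $\theta=\frac1{50}$. By Proposition~\ref{prop:sandwich}, the group $\HH_{k-1}(\Delta)$ is then generated by $|\cI([n])|$ elements and surjects onto $\ZZ^{\cI([n])}$. So the surjection is an isomorphism.

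By \eqref{eq:f}, the quantity $fe^{-\lambda}$ has order $(\lambda/\log n)^{(k-1)/2}e^{-t_n}$. In (2) it tends to $0$, so with high probability there are no isolated $k$-cliques. Then (1) gives the vanishing for $j=k-1$, and Corollary~\ref{cor:acyclic} gives it for smaller $j$.

In (3), the sparse case follows from Lemma~\ref{lem:sparse} with $m=n$ and $\bk=\QQ$. In the dense case $fe^{-\lambda}\to\infty$, so Lemma~\ref{lem:moment}(2) provides an isolated clique and Proposition~\ref{prop:sandwich}(1) applies.
\end{proof}

\section{Exact Nonvanishing of Syzygies}\label{sec:nonvanishing}

Theorem~\ref{thm:nonvanishing} concerns all induced subcomplexes at once, and these are far too numerous for a union bound. We use the following observation instead. Suppose that $p\to0$ is dense, $\epsilon n\le m\le(1-\epsilon)n$, and $d\le2\lambda$. The fraction of $m$-sets that contain $k$ given vertices and avoid $d$ other given vertices is
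\begin{equation}\label{eq:fraction}
\binom{n-k-d}{m-k}\Big/\binom nm\ \ge\ (\epsilon/2)^{k+d}\ \geq\ e^{-O(\lambda)}.
\end{equation}
This is much larger than the failure probabilities in Sections~\ref{sec:filling} and~\ref{sec:threshold}. So those results survive when a random set is conditioned to avoid any prescribed $2\lambda$ vertices.

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
Since $I_\Delta$ is generated by quadratic monomials, the Taylor resolution gives $\beta_{i,i+k}=0$ for $i<k$. Put $m=i+k$. By \eqref{eq:hochster}, we must show that some $m$-set has $h(W)\ne0$ if $2k\le m\le n-\delta_k$, and that none does if $m>n-\delta_k$.

\smallskip
\emph{Nonvanishing.} Suppose that a $k$-clique $\sigma$ has coefficient $\pm1$ in an integral cycle of $\Delta|_{W_0}$, and that $W_0\cap N(\sigma)=\emptyset$. Then $h(W)\ne0$ over every field whenever $W_0\subseteq W\subseteq[n]\setminus N(\sigma)$, because $\sigma$ appears in no boundary of $\Delta|_W$. This covers all $m$ with $|W_0|\le m\le n-\deg(\sigma)$.

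For $m\le n/2$ we follow \cite{EY} and use the boundary of the $k$-dimensional cross-polytope. For $k\ge2$ its graph is regular, with $2k$ vertices and $2k(k-1)$ edges, and hence balanced. Since $np^{k-1}\to\infty$, with high probability the number of copies in $G$ is asymptotic to its mean \cite[\S3.1]{JLR}. The expected number of non-induced copies is $O(p)$ times that mean, so an induced copy exists. For $k=1$ we only need two nonadjacent vertices. Let $W_0$ be the vertex set of the copy and let $\sigma$ be one of its facets. With high probability all vertex degrees in $G$ are $o(n)$, so this covers $2k\le m\le n/2$.

For $m\ge n/2$ and sparse $p$, use Lemma~\ref{lem:sparse}. For dense $p$, choose $\sigma$ with $\deg(\sigma)=\delta_k\le2\lambda$. By Remark~\ref{rmk:wop}, w.o.p.\ Proposition~\ref{prop:sandwich}(1) fails for only a fraction $e^{-\omega(\lambda)}$ of the sets of size $\lfloor n/2\rfloor$. By \eqref{eq:fraction}, it holds for some such set $W_0$ in which $\sigma$ is isolated. This covers $n/2\le m\le n-\delta_k$.

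\smallskip
\emph{Vanishing.} If $\lambda\le\frac23\log f$, then $\delta_k=0$ with high probability by Lemma~\ref{lem:moment}(2), and there is nothing to prove. So assume $\lambda\ge\frac23\log f$, and put $\gamma=\frac1{100}$. With high probability $\delta_k\le2\lambda$, any $k+1$ vertices have at most $\gamma\lambda/2$ common neighbors, and the conclusion of Lemma~\ref{lem:adjacent} holds.

Choose a constant $0<\rho<\frac14$ so small that $2(4\rho)^{\gamma\lambda/4}\le n^{-k-1}$ for large $n$. Let $B\subseteq[n]$ omit each vertex independently with probability $\rho$. Take $\theta=\gamma/4$. Call $B$ \emph{good} if, for all $W\supseteq B$, we have $\HH_{k-2}(\Delta|_W)=0$ and every $B$-thick $(k-1)$-cycle of $\Delta|_W$ bounds in $\Delta|_W$. Since $\lambda=o(n)$, w.o.p.\ $|B|\ge n/2$. By Theorem~\ref{thm:filling}, Corollary~\ref{cor:acyclic} and Remark~\ref{rmk:wop}, with high probability $G$ is such that $B$ is good with probability at least $1-\frac14\rho^{2\lambda}$. Fix a graph $G$ with all of these properties.

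Let $W=[n]\setminus T$ with $|T|<\delta_k$. Call a $k$-clique $\sigma\subseteq W$ \emph{weak} if $\deg_W(\sigma)<\gamma\lambda/2$. If two weak cliques $\sigma,\sigma'$ were adjacent, then one of them would have degree at least $2\gamma\lambda$, giving
\[
|T|\ge|N(\sigma)\cup N(\sigma')|-\gamma\lambda\ge\big(\delta_k+2\gamma\lambda-\tfrac12\gamma\lambda\big)-\gamma\lambda>\delta_k .
\]
So no two weak cliques are adjacent. Every weak clique has a common neighbor in $W$, because $|T|<\delta_k$. Hence every $(k-1)$-cycle of $\Delta|_W$ is homologous to one with no weak faces.

Condition on $B\subseteq W$, an event of probability $\rho^{|T|}\ge\rho^{2\lambda}$. Then $B$ is good with probability at least $\frac34$. For each $k$-clique in $W$ that is not weak, fix $\lceil\gamma\lambda/2\rceil$ of its common neighbors in $W$. If the clique is not $B$-thick, then $B$ omits at least $\gamma\lambda/4$ of them. This has probability at most $2(4\rho)^{\gamma\lambda/4}\le n^{-k-1}$. So there is a good set $B\subseteq W$ for which all of these cliques are $B$-thick. It follows that $\HH_{k-1}(\Delta|_W)=\HH_{k-2}(\Delta|_W)=0$, and thus $h(W)=0$ over every field.
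\end{proof}

\section{Normal Distribution of Every Row}\label{sec:normal}

We abbreviate $\beta_{i,i+k}(S/I_\Delta)$ to $\beta_{i,i+k}$, and we write
\[
\Sigma_i:=\sum_{\sigma\text{ a $k$-clique}}\binom{n-k-\deg(\sigma)}i=\sum_{|W|=i+k}|\cI(W)|.
\]
By Proposition~\ref{prop:sandwich}, the main task is to show that the sets $\cJ(W)$ contribute much less than this.

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
We may assume $\epsilon<\frac12$. All estimates are uniform in $\epsilon n\le i\le(1-\epsilon)n$. Put $t=\epsilon/8$, choose $\gamma>0$ with $t^{-\gamma}\le e^{\epsilon/16}$, and set $\theta=\epsilon\gamma/10$.

By Lemma~\ref{lem:moment}(1) and \eqref{eq:fraction}, with high probability $\Sigma_i\ge e^{-O(\lambda)}\binom n{i+k}$. By Remark~\ref{rmk:wop}, w.o.p.\ Proposition~\ref{prop:sandwich}(3) fails for only a fraction $e^{-\omega(\lambda)}$ of the $(i+k)$-sets, for every $i$. For any $W$, both $h(W)$ and $|\cI(W)|$ are at most $n^k=e^{O(\lambda)}$. The exceptional sets thus contribute $o(\Sigma_i)$, and it suffices to prove that
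\begin{equation}\label{eq:goal}
\sum_{|W|=i+k}|\cJ(W)|=o(\Sigma_i).
\end{equation}

With high probability, every $k$-clique has degree at most $\lambda^2$ and also $o(n)$, and any $k+1$ vertices have at most $\gamma\lambda/4$ common neighbors. Call a $k$-clique \emph{suspect} if it is adjacent to a $k$-clique of degree less than $\gamma\lambda$.

Fix a $k$-clique $\sigma$. Let $V'=[n]\setminus(\sigma\cup N(\sigma))$ and $n'=|V'|$. We count the $(i+k)$-sets $W$ with $\sigma\in\cJ(W)$. The set $W\cap N(\sigma)$ has some size $r\le k\sqrt\lambda$, so it can be chosen in at most $(\lambda^2+1)^{k\sqrt\lambda}=e^{o(\lambda)}$ ways. The set $W\cap V'$ can then be chosen in
\[
\binom{n'}{i-r}\le(2/\epsilon)^r\binom{n'}i\le e^{o(\lambda)}\binom{n'}i
\]
ways. So the count is at most $e^{o(\lambda)}\binom{n'}i$.

If $\sigma$ is not suspect, we can do better. Each of the at most $k\lambda^2$ cliques $\sigma'$ adjacent to $\sigma$ has at least $\gamma\lambda/2$ common neighbors in $V'$. The number of these in a random $(i-r)$-subset of $V'$ is hypergeometric, with mean at least $\epsilon\gamma\lambda/4\ge2\theta\lambda$. Hence only a fraction $e^{-\Omega(\lambda)}$ of the choices of $W\cap V'$ give $\deg_W(\sigma')<\theta\lambda$ for some $\sigma'$. Summing over $\sigma$, we obtain
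\begin{equation}\label{eq:J}
\sum_{|W|=i+k}|\cJ(W)|\le e^{-\Omega(\lambda)}\Sigma_i+e^{o(\lambda)}\sum_{\sigma\text{ suspect}}\binom{n-k-\deg(\sigma)}i .
\end{equation}

To treat the last sum, let $\Phi(s)=\sum_\sigma s^{\deg(\sigma)}$, and let $\Psi(s)$ be the same sum restricted to suspect cliques. The indicator of $\deg(\sigma')<\gamma\lambda$ is at most $t^{\deg(\sigma')-\gamma\lambda}$. So \eqref{eq:pair} gives
\begin{equation}\label{eq:suspect}
\bE[\Psi(s)]\le kf\lambda\,e^{-(1-s)\lambda}e^{-(1-\epsilon/4)\lambda}.
\end{equation}
If $\log f\le(1-\epsilon/2)\lambda$, then the case $s=1$ shows that with high probability there are no suspect cliques, and \eqref{eq:goal} follows.

Otherwise $\lambda=O(\log n)$. For $d\le\lambda^2$ we then have
\[
\binom{n-k-d}i=(1+o(1))\binom{n-k}i\Big(1-\frac in\Big)^d .
\]
It is therefore enough to show that $\Psi(s)\le e^{-\Omega(\lambda)}\Phi(s)$ for all $s\in[\epsilon,1-\epsilon]$ at once. Fix a finite grid in this interval, containing both endpoints and with gaps at most $\frac1{10}$. Since $(1-s)^2\le1-\epsilon$, Lemma~\ref{lem:moment}(2) applies at each grid point. Together with \eqref{eq:suspect} and Markov's inequality, it shows that with high probability
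\[
\Phi(s)\ge\tfrac12fe^{-(1-s)\lambda}\qquad\text{and}\qquad\Psi(s)\le fe^{-(1-s)\lambda-\lambda/2}
\]
at every grid point. Both functions are nondecreasing, so $\Psi\le2e^{-2\lambda/5}\Phi$ on the whole interval. With \eqref{eq:J}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
We use the de Moivre--Laplace theorem in the form
\begin{equation}\label{eq:llt}
2^{-N}\binom Ni=\sqrt{\frac2{\pi N}}\,\Big(e^{-2(i-N/2)^2/N}+o(1)\Big)\qquad\text{uniformly in }i.
\end{equation}

Suppose first that $p$ is dense. With high probability $\delta_k\le2\lambda=o(n)$, so
\[
\Sigma:=\sum_i\Sigma_i=\sum_\sigma2^{\,n-k-\deg(\sigma)}\ge2^{n-o(n)}.
\]
For $i\notin[n/4,3n/4]$, both $\beta_{i,i+k}$ and $\Sigma_i$ are at most $n^k\binom n{i+k}\le2^{0.9n}$. For the remaining $i$, Theorem~\ref{thm:formula} applies. Hence $b_k=(1+o(1))\Sigma$, and uniformly in $i$ and $\bk$,
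\[
\frac{\beta_{i,i+k}}{b_k}=(1+o(1))\frac{\Sigma_i}{\Sigma}+o(1/n).
\]
The distribution $i\mapsto\Sigma_i/\Sigma$ is a mixture of symmetric binomial distributions. The clique $\sigma$ contributes the one with $N=n-k-\deg(\sigma)$ trials, with weight proportional to $2^{-\deg(\sigma)}$. The cliques of degree above $\delta_k+(k+2)\log_2n$ have total weight at most $n^{-2}$. Every other clique has $N=2\mu+O(\log n)=(1-o(1))n$. The theorem now follows from \eqref{eq:llt}.

Suppose next that $p$ is sparse, so that $\mu=n/2$ with high probability. Let $g(m)$ be the average of $h(W)$ over the $m$-sets, so that $\beta_{i,i+k}=\binom n{i+k}g(i+k)$. Adding a vertex $v$ to $W$ changes $h(W)$ by at most the number of $k$-cliques and $(k+1)$-cliques of $G$ containing $v$. Average over all pairs $(W,v)$ with $|W|=m$ and $v\notin W$. Since $\bE[F_{k+1}]\le f\lambda$, we find that with high probability, for all $m$ and all fields,
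\[
|g(m+1)-g(m)|\le\frac{kF_k+(k+1)F_{k+1}}n\le\frac{f(\log n)^2}n .
\]
On the other hand, Lemma~\ref{lem:sparse} gives $g_0:=g(\lfloor n/2\rfloor)\ge4^{-k}fn^{-1/10}$. It follows that $g(m)=(1+o(1))g_0$ uniformly for $|m-n/2|\le n^{2/3}$. For all other $m$ we have $g(m)\le F_k\le ng_0$ and $\binom nm\le2^ne^{-2n^{1/3}}$, so these terms are negligible. Thus $b_k=(1+o(1))2^ng_0$, and the theorem again follows from \eqref{eq:llt}.
\end{proof}

\begin{remark}\label{rmk:center}
With high probability $\delta_k\le2\lambda$ in both the sparse and dense cases. If $\lambda\gg\log n$, then $\delta_k=(1+o(1))np^k$ by Chernoff's inequality. So $\mu=n/2+o(\sqrt n)$ exactly when $np^k\ll\sqrt n$. For larger $p$, the peak lies about $np^k/2$ to the left of $n/2$, which is at least a constant multiple of the standard deviation. In that range \cite[Conjecture~6.4]{EY} must be read with the center $\mu$.
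\end{remark}

\begin{remark}
For $k=1$ and $p=c/n$ with $0<c<1$, the cycle space of $G$ has dimension $o(n)$ with high probability. A given edge lies in $\binom{n-2}{m-2}$ of the $m$-sets. Counting vertices and edges therefore gives $\beta_{i,i+1}\sim(\frac12-\frac c8)\,n\binom ni$ for $i=n/2+o(n)$. The arXiv version of \cite[Theorem~1.4]{EY} has the constant $\frac{1-c}2$, which comes from using $\binom n{m-2}$ for this count. The Gaussian shape is unaffected.
\end{remark}

Theorem~\ref{thm:formula} determines the total $b_k$ when $p$ is dense. When $\lambda\to0$ we have $F_{k-1}+F_{k+1}=o(f)$, so $h(W)$ is within $o(f)$ of the number of $k$-cliques in $W$, and $b_k\sim2^{n-k}f$. Between these ranges we have proved that the row is Gaussian, but we have not computed its height.

\begin{question}
Does the formula of Theorem~\ref{thm:formula} remain valid when $1\ll np^k\ll\log n$?
\end{question}

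\section{Projective Dimension and Homotopy Type}\label{sec:pdim}

We finish with the much-studied case $p=n^{-\alpha}$. Fix $d\ge1$ and $\frac1{d+1}<\alpha<\frac1d$. Dochtermann and Newman \cite[Theorem~3]{DN} proved that with high probability $\pdim(S/I_\Delta)=n-d-1$ over $\QQ$, and that it lies between $n-d-1$ and $n-d/2$ over any field.

\begin{cor}\label{cor:pdim}
With high probability, $\pdim(S/I_\Delta)=n-d-1$ over every field.
\end{cor}

\begin{proof}
Theorem~\ref{thm:nonvanishing} applies to each row $1\le k\le d+1$. For $k\le d$ we have $\delta_k\ge np^k/2\to\infty$ with high probability, while $\delta_{d+1}=0$ by Lemma~\ref{lem:sparse}. So row $d+1$ ends in column $n-d-1$, and the earlier rows end sooner. By \eqref{eq:hochster}, a row $k>d+1$ vanishes beyond column $n-k$.
\end{proof}

The following statement was conjectured by Kahle \cite{Kah14}, who proved it up to rational homotopy equivalence. We use the formulation recorded in \cite[\S2]{DN}.

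\begin{cor}\label{cor:bouquet}
If $d\ge3$, then with high probability $\Delta$ is homotopy equivalent to a bouquet of $d$-spheres.
\end{cor}

\begin{proof}
We use two published results, each of which holds with high probability. Since $\alpha<\frac13$, the complex $\Delta$ is simply connected \cite[Theorem~3.4]{Kah09}. Since $\frac1{d+1}<\alpha<\frac1d$, it collapses to a complex of dimension at most $d$ \cite{Mal}. Theorem~\ref{thm:integral}(2) with $k=d$ gives $\HH_j(\Delta;\ZZ)=0$ for all $j<d$. So $\Delta$ is simply connected, and its reduced homology is free and concentrated in degree $d$. The Hurewicz and Whitehead theorems complete the proof.
\end{proof}

\begin{thebibliography}{DHK13}

\bibitem[BW19]{BW} E.~Babson and V.~Welker, \emph{Higher dimensional connectivity and minimal degree of random graphs with an eye towards minimal free resolutions}, arXiv:1904.08287.

\bibitem[BT85]{BT} B.~Bollob\'as and A.~Thomason, \emph{Random graphs of small order}, Random Graphs '83, North-Holland, 1985, 47--97.

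\bibitem[BEY22]{BEY} C.~Booms-Peot, D.~Erman, and J.~Yang, \emph{Characteristic dependence of syzygies of random monomial ideals}, SIAM J. Discrete Math. \textbf{36} (2022).

\bibitem[BH93]{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[DHK13]{DHK} B.~DeMarco, A.~Hamm, and J.~Kahn, \emph{On the triangle space of a random graph}, J. Comb. \textbf{4} (2013).

\bibitem[DN23]{DN} A.~Dochtermann and A.~Newman, \emph{Random subcomplexes and Betti numbers of random edge ideals}, Int. Math. Res. Not. (2023); arXiv:2104.12882.

\bibitem[EEL15]{EEL} L.~Ein, D.~Erman, and R.~Lazarsfeld, \emph{Asymptotics of random Betti tables}, J. Reine Angew. Math. \textbf{702} (2015).

\bibitem[EL12]{EL} L.~Ein and R.~Lazarsfeld, \emph{Asymptotic syzygies of algebraic varieties}, Invent. Math. \textbf{190} (2012).

\bibitem[EY18]{EY} D.~Erman and J.~Yang, \emph{Random flag complexes and asymptotic syzygies}, Algebra Number Theory \textbf{12} (2018).

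\bibitem[Gro10]{Gro} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[HKP17]{HKP} C.~Hoffman, M.~Kahle, and E.~Paquette, \emph{The threshold for integer homology in random $d$-complexes}, Discrete Comput. Geom. \textbf{57} (2017); arXiv:1308.6232.

\bibitem[J{\L}R00]{JLR} S.~Janson, T.~{\L}uczak, and A.~Ruci\'nski, \emph{Random graphs}, Wiley, 2000.

\bibitem[Kah09]{Kah09} M.~Kahle, \emph{Topology of random clique complexes}, Discrete Math. \textbf{309} (2009).

\bibitem[Kah14]{Kah14} M.~Kahle, \emph{Sharp vanishing thresholds for cohomology of random flag complexes}, Ann. of Math. \textbf{179} (2014), 1085--1107.

\bibitem[{\L}P18]{LP} T.~{\L}uczak and Y.~Peled, \emph{Integral homology of random simplicial complexes}, Discrete Comput. Geom. \textbf{59} (2018); arXiv:1607.06985.

\bibitem[Mal19]{Mal} G.~Malen, \emph{Collapsibility of random clique complexes}, arXiv:1903.05055.

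\bibitem[NP18]{NP} A.~Newman and E.~Paquette, \emph{The integer homology threshold in $Y_d(n,p)$}, arXiv:1808.10647.

\end{thebibliography}

\end{document}
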